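\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\MST}{\mathit{MST}}
\newcommand{\supp}{\mathrm{supp}}

\title{An Asymptotic FPTAS for Vehicle Routing in Every Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent In capacitated vehicle routing with unsplittable demands, customers in a metric space
must be served from a depot by tours of bounded load and minimum total length.
We give a deterministic polynomial time algorithm that, in every metric, finds a solution of cost
\[
 \OPT+O\Big(\sqrt{\OPT\cdot\MST}\cdot\log^{3/2}\big(2+\OPT/\MST\big)\Big),
\]
where $\MST$ is the weight of a minimum spanning tree. For any $\varepsilon>0$ it achieves
$(1+\varepsilon)\OPT+\tilde O(1/\varepsilon)\cdot\MST$. This trade-off is optimal up to
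logarithmic factors, even for fixed $\varepsilon$, unless $\mathbf P=\mathbf{NP}$.

The algorithm rounds a column-based linear program. The main observation is that its columns can
be restricted, almost without loss, to routes with $O(\log\frac1\varepsilon)$ stops.

For {\sc Train Delivery}, the case of a line, we lower the exponent in Rothvo\ss's bound
$\OPT+O(\OPT^{3/5})$ to $1/2+o(1)$. We show that $1/2$ is the correct exponent for both the
integrality gap and the approximability.
\end{abstract}

\section{Introduction}

Column-based linear programs are a standard tool for packing and routing problems. We study how
well they can be rounded for {\sc Vehicle Routing}. The input consists of a depot $o$, a set $V$
of $n$ customers with sizes $s_v\in(0,1]$, and a metric $d$ on $V\cup\{o\}$, in which points may
coincide. The customers must be partitioned into \emph{tours} through $o$, each of total size
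(\emph{load}) at most $1$. The goal is to minimize the total length.

A \emph{route} $R$ is a sequence of \emph{stops} $(v_1,\mu_1),\ldots,(v_j,\mu_j)$ with $v_i\in V$,
positive integers $\mu_i$, and $\sum_i\mu_is_{v_i}\le1$. One should think of the stop $(v,\mu)$
as reserving $\mu$ slots of size $s_v$. Let $c_R$ be the length of the closed walk
$o,v_1,\ldots,v_j,o$, and let $a_{vR}$ be the number of slots that $R$ reserves at $v$. Our
relaxation is
\begin{equation}\label{eq:LP}
 \OPT_f=\min\Big\{c^Tx \;\Big|\; \sum_R a_{vR}\,x_R\ge1\ \ \forall v\in V,\ x\ge\mathbf 0\Big\}.
\end{equation}
Forbidding repeated customers gives the \emph{set partitioning LP}. The $q$-route relaxation
\cite{CMT} lies between the two, so an upper bound in terms of $\OPT_f$ applies to all three.

To see what a rounding procedure has to do, suppose that all customers are at distance about $1$
from the depot. Cut a traveling salesman tour into $O(\MST/\delta)$ \emph{segments} of length
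$\delta$. Within a segment, a customer can take any slot that is large enough, at the price of a
detour of length $O(\delta)$. Sort each segment by size and round $x$ so that every prefix of
every segment keeps roughly its number of slots. Then only a few customers per segment are left
over. Up to logarithmic factors, serving them separately costs $\MST/\delta$.

The difficulty lies in the detours. A route with $k$ stops in different segments becomes longer by
$k\delta$, and for small customers $k$ can be huge. On a line this does not matter, because a
train passes all points on its way. In a general metric it ruins the bound.

We show that routes with many stops are never needed. By LP duality it suffices to check this for
one vector of customer prices at a time. If a route has many stops, then by the pigeonhole
principle two disjoint sets of them have the same rounded \emph{price}. We replace the heavier set
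by a second copy of the lighter one. Neither load nor length increases, and in the end only
$k=O(\log\frac1\varepsilon)$ stops remain. Rounding prices rather than sizes is essential, since
the capacity may not be violated at all. With $\delta=\varepsilon/k$, the total loss becomes
$O(\varepsilon)\OPT_f+\tilde O(1/\varepsilon)\MST$.

\subsection{Related work}

If all customers are at one point, the problem is {\sc Bin Packing}. Karmarkar and Karp \cite{KK}
achieved additive error $O(\log^2\OPT)$, and Hoberg and Rothvo\ss{} \cite{HR} achieved
$O(\log\OPT)$. Constant additive error was recently shown to be $\mathbf{NP}$-hard \cite{OAI}.

If the metric is $[0,1]$ with the depot at $0$, the problem is {\sc Train Delivery}. Das, Mathieu
and Mozes \cite{DMM} gave an asymptotic PTAS. Eisenbrand, Kakimura, Rothvo\ss{} and Sanit\`a
\cite{EKRS} bounded the additive integrality gap by $O(\sqrt n\log^{3/2}n)$, where $n$ may be far
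larger than $\OPT$. Our starting point is the paper of Rothvo\ss{} \cite{R}, whose entropy
rounding method gave an asymptotic FPTAS with error $O(\OPT^{3/5})$. From there we take the plan of
controlling the sorted prefixes at all locations by a single discrepancy argument.

In general metrics, tour partitioning \cite{HRK,AG} turns a traveling salesman tour of length
$\tau$ into a solution of cost $2\,\OPT+\tau$. Friggstad, Mousavi, Rahgoshay and Salavatipour
\cite{FMRS} obtained $(1+\ln2+\varepsilon)\OPT+\tau$; see also \cite{BTV,ZX} for work on the
worst-case ratio. Better ratios are known for trees \cite{MZ} and for the plane \cite{GMZ}. The
latter paper also groups nearby customers and treats instances with many tours separately.
For random instances in the plane, Bramel and Simchi-Levi \cite{BS} proved that the relative gap
of the set partitioning LP tends to zero.

\subsection*{Our contributions}

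Write $\MST$ for the weight of a minimum spanning tree on $V\cup\{o\}$. We determine, up to
logarithmic factors, the additive term that a $(1+\varepsilon)$-approximation needs.
\begin{itemize}
\item In every metric, a solution of cost
$(1+\varepsilon)\OPT_f+O(\frac1\varepsilon\log^3\frac1\varepsilon)\MST$ can be found in time
polynomial in the input length and $\frac1\varepsilon$ (Theorem~\ref{thm:main}). In particular, the
three relaxations above are asymptotically tight on every family of instances with
$\MST=o(\OPT)$, with no geometric or probabilistic assumption.
\item For some constant $\kappa>0$ and every small fixed $\varepsilon$, the guarantee
$(1+\varepsilon)\OPT+\frac\kappa\varepsilon\MST$ is $\mathbf{NP}$-hard to achieve
(Theorem~\ref{thm:hard}).
\item For {\sc Train Delivery}, the optimal exponent of the additive error is $1/2$
(Theorem~\ref{thm:train}).
\end{itemize}
We do not improve the bound $O(\log\OPT)$ for {\sc Bin Packing} itself, which remains the central
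open question in this line of work. We also do not know whether the factor
$\log^3\frac1\varepsilon$ can be removed.

\subsection*{Organization}

Section~\ref{sec:prelim} collects basic facts. Section~\ref{sec:sparse} shows that few stops
suffice, and Section~\ref{sec:main} proves the main theorem. The lower bound is in
Section~\ref{sec:lower}, and Section~\ref{sec:train} treats {\sc Train Delivery}. The Appendix
explains how the LP is solved.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm, $r_v:=d(o,v)$ and $s(U):=\sum_{v\in U}s_v$. We may assume
$\MST>0$. Every route satisfies $c_R\ge2\sum_va_{vR}s_vr_v$, and $r_v\le\MST$ for all $v$. The tours
of a solution form a connected graph. Hence
\begin{equation}\label{eq:basic}
 2\sum_{v\in V}s_vr_v\le\OPT_f\le\OPT\le2n\cdot\MST\qquad\text{and}\qquad\MST\le\OPT .
\end{equation}
Deleting customers does not increase $\OPT_f$. We fix a cycle through $V\cup\{o\}$ of length at
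most $2\MST$, and shortcut it whenever we pass to a subset of the customers. Tour partitioning
applied to this cycle gives the following.

\begin{lemma}[Altinkemer and Gavish \cite{AG}]\label{lem:itp}
For any $U\subseteq V$, one can compute in polynomial time feasible tours that serve $U$ and have
total length at most $2\MST+4\sum_{v\in U}s_vr_v$.
\end{lemma}

The length of a segment will be proportional to its distance from the depot.

\begin{lemma}\label{lem:seg}
Let $0<\delta\le\frac12$. Any set of customers can be partitioned in polynomial time into
\emph{segments} $C$, each with a number $r_C$, such that
\begin{itemize}
\item $C$ lies on a path of length at most $\delta r_C$, and $r_C/2\le r_v\le2r_C$ for all $v\in C$;
\item $\sum_Cr_C\le3\MST/\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Walk along the cycle. At the first unassigned customer $u$, open a segment $C$ with $r_C:=r_u$.
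Put into it all customers reached within a further length of $\delta r_u$, and repeat. The first
property follows from the triangle inequality. For every segment but the last, the walk to the
start of the next one is longer than $\delta r_C$. Thus $\sum_Cr_C\le2\MST/\delta+\MST$.
\end{proof}

\section{Knapsack revisited}\label{sec:sparse}

From now on, $\varepsilon\le\frac1{16}$ is a power of two and $k:=2\log\frac1\varepsilon+2$. For
prices $p\in\mathbb R_{\ge0}^V$, write $p(R):=\sum_va_{vR}p_v$. The next lemma combines the scaling
of profits due to Ibarra and Kim \cite{IK} with the exchange argument of Eisenbrand and
Shmonin \cite{ES}.

\begin{lemma}\label{lem:sparse}
For any prices $p\ge\mathbf0$ and any route $R$, there is a route $R'$ with at most $k$ stops such
that $c_{R'}\le c_R$ and $p(R')\ge(1-2\varepsilon)p(R)$.
\end{lemma}
\begin{proof}
Scale the prices so that $p(R)=1$; the case $p(R)=0$ is trivial. The route $R'$ will visit a
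subset of the customers of $R$, once each and in the same order, so $c_{R'}\le c_R$. Call a customer
of $R$ \emph{cheap} if $p_v<\varepsilon$ and \emph{expensive} otherwise.

If there are cheap customers, let $u$ be one that maximizes $p_u/s_u$, and let $S$ be the total size
of the cheap slots. Replace all cheap slots by $\lfloor S/s_u\rfloor$ slots at $u$. The load does
not increase, and the price drops by at most $p_u<\varepsilon$.

For expensive $v$, let $\pi_v:=\lfloor p_v/\varepsilon^2\rfloor\ge1$. Let
$P:=\sum_{v\text{ expensive}}a_{vR}\pi_v\le\varepsilon^{-2}$. Consider the finitely many
non-negative integer vectors $z$, indexed by the expensive customers, with $\pi^Tz=P$. Choose one
that minimizes $s^Tz$, breaking ties lexicographically.

Suppose that $2^{|\supp(z)|}>P+1$. Every subset of $\supp(z)$ has its $\pi$-sum in
$\{0,\ldots,P\}$, so two distinct subsets $I,I'$ have the same sum. Then both vectors
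$z\pm(\mathbf1_I-\mathbf1_{I'})$ are admissible, and one of them would have been preferred to $z$.
This contradiction shows that $|\supp(z)|\le\log(P+1)\le k-1$.

Replace the expensive slots by $z$. By the choice of $z$, the load does not increase. The new slots
have price at least $\varepsilon^2P$. The route $R$ had at most $1/\varepsilon$ expensive slots, so
their price was at most $\varepsilon^2P+\varepsilon$.
\end{proof}

Routes with few stops can be optimized by dynamic programming. This leads to the following
statement, which we prove in Appendix~\ref{sec:LP}.

\begin{lemma}\label{lem:LP}
Suppose that there are at most $n$ customers, all with $s_v>1/n$ and $r_v>0$. In time polynomial
in $n$, $1/\varepsilon$ and the input length, one can compute a feasible solution $x$ of
\eqref{eq:LP} that uses only routes with at most $k$ stops and has
$c^Tx\le(1+O(\varepsilon))\OPT_f$.
\end{lemma}

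\section{The main theorem}\label{sec:main}

We first state the rounding step for a general matrix. It is a weighted form of Bohus's argument
for the discrepancy of permutations \cite{B}, which rests on the method of Beck and Fiala \cite{BF}.

\begin{lemma}\label{lem:round}
Let $A$ be a non-negative matrix with column sums at most $1$, whose rows are partitioned into
ordered lists of at most $m$ rows each. Given $x\ge\mathbf0$ and costs $c$, one can compute in
polynomial time an integral $y\ge\mathbf0$ such that $c^Ty\le c^Tx$ and, for every prefix $P$ of
every list,
\[
 \Big|\sum_{i\in P}(A_iy-A_ix)\Big|\le4\log m+4 .
\]
\end{lemma}
\begin{proof}
Start with $y:=x$. Each $y_j$ will stay in $[\lfloor x_j\rfloor,\lceil x_j\rceil]$. A column is
\emph{active} if $y_j$ is not integral. The \emph{weight} of a set of rows is the sum of its
entries in active columns.

Each list has a budget $q$ and at most $q$ \emph{guarded} prefixes. Initially $q=m$ and all
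non-empty prefixes are guarded. Whenever the weight $W$ of a list is less than $2q$, we
\emph{reset} the list. That is, we put $q:=\lfloor W/4\rfloor$ and from then on guard only
$P_1,\ldots,P_q$, where $P_i$ is the shortest prefix whose current weight is at least $4i$.

After the resets that are due, every list satisfies $q\le W/2$. Since the column sums are at most
$1$, the number of guarded prefixes is at most half the number of active columns. As long as there
is an active column, some non-zero direction supported on the active columns therefore preserves
all guarded prefix sums. Choose its sign so that the cost does not increase, and move until another
variable becomes integral. Repeat until $y$ is integral.

Now fix a prefix $P$. Its sum does not change before the first reset of its list. At a reset, let
$w$ be the weight of $P$ and let $i:=\lfloor w/4\rfloor$, with $P_0:=\emptyset$. Then
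$P_i\subseteq P$, and $P\setminus P_i$ has weight less than $4$. So the sum over $P$ changes by at
most $4$ until the next reset or the end of the process.

At the first reset, $W<2m$. A reset at weight $W$ can be followed by another only if $W\ge4$, and
the next one happens at weight less than $W/2$. Thus a list is reset at most $\log m+1$ times.
\end{proof}

\begin{theorem}\label{thm:main}
For any instance of {\sc Vehicle Routing} and any $0<\varepsilon\le\frac12$, a deterministic
algorithm finds a solution of cost at most
\[
 (1+\varepsilon)\OPT_f+O\Big(\frac1\varepsilon\log^3\frac1\varepsilon\Big)\cdot\MST
\]
in time polynomial in the input length and $1/\varepsilon$.
\end{theorem}
\begin{proof}
After rescaling $\varepsilon$, it suffices to obtain a factor $1+O(\varepsilon)$ for powers of two
$\varepsilon\le\frac1{16}$. Customers with $r_v=0$ are served for free. All customers with
$s_v\le1/n$ fit into one tour of length at most $2\MST$. We remove both kinds and compute a
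solution $x$ for the others by Lemma~\ref{lem:LP}. Put
\[
 \delta:=\varepsilon/k,\qquad J:=\lceil\log(1/\delta)\rceil,\qquad m:=\varepsilon^{-3},
 \qquad h:=4\log m+4 .
\]
The numbers $k$, $J$ and $h$ are all $O(\log\frac1\varepsilon)$. Form segments with parameter
$\delta$ by Lemma~\ref{lem:seg}.

A customer is \emph{small} if $s_v\le2^{-J}$, which implies $s_v\le\delta$. Otherwise it is
\emph{large}, and its \emph{class} is the index $j\in\{1,\ldots,J\}$ with $2^{-j}<s_v\le2^{1-j}$.
For each segment and class, sort the customers by non-increasing size and cut the sequence into
lists of $m$ customers. The last list may be shorter. We call a list \emph{full} if it has $m$
customers.

Define a matrix $A$ whose columns are the routes in $\supp(x)$.
\begin{itemize}
\item A large customer $v$ of class $j$ has a row with entries $2^{-j}a_{vR}$. These rows are
arranged in the lists above.
\item A segment $C$ has one more row, with entries $\sum_{v\in C\text{ small}}s_va_{vR}$. This row
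forms a list of its own.
\end{itemize}
The sum of a column is at most the load of its route. So Lemma~\ref{lem:round} gives an integral
$y$ with $c^Ty\le c^Tx$ and prefix errors at most $h$. We buy $y_R$ copies of each route $R$. Let
$n_C$ be the number of stops that the bought routes make in $C$. If $R$ stops at $v\in C$, then
$r_C\le2r_v\le c_R$. Every route has at most $k$ stops, and therefore
\begin{equation}\label{eq:stops}
 \sum_C\delta\,r_C\,n_C\le\delta k\cdot c^Ty=\varepsilon\cdot c^Ty .
\end{equation}

\medskip\noindent\textbf{Claim (I).} {\sl All customers outside a set $U$ can be assigned to stops
in their own segments, without exceeding the space reserved by any stop. For each segment,}
\[
 s(U\cap C)\le O(\varepsilon)\cdot s(C)+2hJ+h+\delta n_C .
\]

\noindent\emph{Proof of claim.} Consider a list $v_1,v_2,\ldots$ of class $j$, and let
$b:=\lfloor2^jh\rfloor$. Since $x$ is feasible, the bought routes have at least $i-2^jh$ slots at
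$v_1,\ldots,v_i$. This number is an integer, so it is at least $i-b$. Order the slots along the
list and, for $i>b$, give slot number $i-b$ to $v_i$. This slot belongs to one of $v_1,\ldots,v_i$,
so it is large enough. The customers with $i\le b$ go to $U$. Their total size is at most $2h$.

A full list has total size at least $m2^{-J}\ge m\delta/2$. It thus loses at most a fraction
$4h/(m\delta)=4hk\varepsilon^2=O(\varepsilon)$ of its size. A segment has at most $J$ lists of large
customers that are not full, and together they lose at most $2hJ$.

Let $S$ be the total size of the small customers of $C$. The stops at these customers reserve a
total space of at least $S-h$. Insert the small customers one at a time into any such stop that
still has room, and put those that fit nowhere into $U$. If this happens at all, then every such
stop ends with less than $\delta$ unused space. So the size put into $U$ is at most
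$h+\delta n_C$.\hfill$\lozenge$

\medskip\noindent\textbf{Claim (II).} {\sl The customers outside $U$ can be served at cost at most
$(1+2\varepsilon)c^Ty$.}

\medskip\noindent\emph{Proof of claim.} Whenever a bought route stops at $v\in C$, let it walk to
both ends of the path that contains $C$ and return to $v$. On the way it collects the customers
assigned to this stop. The detour has length at most $2\delta r_C$, so by \eqref{eq:stops} all
detours together cost at most $2\varepsilon c^Ty$. The loads are at most $1$, and shortcutting
gives feasible tours.\hfill$\lozenge$

\medskip
We serve $U$ by Lemma~\ref{lem:itp}. By \eqref{eq:basic} we have
$\sum_Cr_Cs(C)\le2\sum_vs_vr_v\le\OPT_f$. Together with Claim~(I), Lemma~\ref{lem:seg} and
\eqref{eq:stops}, this gives
\[
 \sum_{v\in U}s_vr_v\le2\sum_Cr_C\,s(U\cap C)
 \le O(\varepsilon)\OPT_f+O(hJ)\cdot\frac{\MST}{\delta}+2\varepsilon c^Ty .
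\]
Since $c^Ty\le(1+O(\varepsilon))\OPT_f$ and $hJ/\delta=O(\frac1\varepsilon\log^3\frac1\varepsilon)$,
the theorem follows.
\end{proof}

\begin{corollary}\label{cor:main}
In deterministic polynomial time one can find a solution of cost
\[
 \OPT_f+O\Big(\sqrt{\OPT_f\cdot\MST}\cdot\log^{3/2}\big(2+\OPT_f/\MST\big)+\MST\Big).
\]
\end{corollary}
\begin{proof}
Let $\rho:=\OPT_f/\MST$, so that $\rho\le2n$ by \eqref{eq:basic}. Run the algorithm for all powers
of two $\varepsilon\in[\frac1{4n},\frac12]$ and return the best solution. If $\rho$ is below a
suitable constant, then $\varepsilon=\frac12$ gives the bound. Otherwise one of the values tried
is $\Theta(\rho^{-1/2}\log^{3/2}\rho)$, and this value gives the bound.
\end{proof}

The bound in the abstract follows, because $\OPT_f\le\OPT$ and $\MST\le\OPT$.

\section{A matching lower bound}\label{sec:lower}

We take $m^2$ copies of a matching problem, arranged in an $m\times m$ grid. One grid coordinate is
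encoded in the sizes and the other in the metric, so that a tour that mixes two copies loses
$\Omega(1/m)$. If no copy can be solved on its own, the total loss is of order $m$, while the
optimum is of order $m^2$.

We first recall the reduction of Garey and Johnson \cite{GJ} from {\sc 3-Dimensional Matching} to a
problem about numbers. Let $X_1,X_2,X_3$ be disjoint sets of $q$ elements each. Let
$\mathcal T\subseteq X_1\times X_2\times X_3$ consist of $t$ triples, with each element $e$ in
$\deg(e)\ge1$ of them. Let $\chi$ color the elements with $\{0,\ldots,Q-1\}$, where $Q\ge10$. We
create \emph{tokens}, each with a \emph{role} in $\{1,2,3,4\}$ and an integer \emph{value}.
\begin{itemize}
\item An element $e\in X_j$ has $\deg(e)$ tokens of role $j$. One is \emph{marked} and has value
$\chi(e)Q^j+\sigma_j$, where $\sigma=(1,1,-2)$. The others have value $\chi(e)Q^j$.
\item A triple $(e_1,e_2,e_3)$ has one token of role $4$ and value $-\sum_{j=1}^3\chi(e_j)Q^j$.
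\end{itemize}
There are $t$ tokens of each role. Their values sum to zero and are at most $W:=Q^4$ in absolute
value. Reducing modulo $Q$ repeatedly shows the following.
\begin{itemize}
\item[$(*)$] Four tokens of different roles have total value zero if and only if the three element
tokens have the colors of the corresponding elements of the triple, and are either all marked or
all unmarked.
\end{itemize}
In particular, a perfect matching yields a partition of the tokens into zero-sum quadruples, each
consisting of a triple and tokens of its own three elements.

For each token and each pair $(\ell,i)\in[m]^2$ we create a customer. We call $\ell$ its
\emph{level} and $i$ its \emph{layer}. The customers with the same pair $(\ell,i)$ form a
\emph{copy}. With $\alpha=(1,5,25,-31)$ and $\lambda=(1,1,1,-3)$, a customer of role $j$, value $w$
and level $\ell$ has size
\[
 \frac14+\frac1{1000}\Big(\alpha_j+\frac g{30m}\Big),\qquad\text{where}\quad
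 g:=\lambda_j\Big(\ell+\frac{\ell^2}{100m^2}\Big)+\frac w{1000m^2W}.
\]
The quadratic term uses strict convexity to exclude unwanted solutions of a linear equation, as in
Behrend's construction \cite{Be}. Every copy has total size $t$. Four customers of different roles,
equal level and total value zero have load exactly $1$.

\begin{lemma}\label{lem:gadget}
A feasible tour has at most four customers, and it is of one of the following types.
\begin{itemize}
\item[(A)] Its load is at most $1-\frac1{2000}$.
\item[(B)] It has one customer of each role and load at most $1-\frac1{40000m}$.
\item[(C)] It has one customer of each role, all on the same level, with total value at most $0$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $|g|\le3.1m$, so all sizes lie in $(0.21,0.28)$. Hence five customers do not fit, and a
tour with at most three is of type (A).

For four customers, the terms $g/(30m)$ sum to less than $\frac12$ in absolute value. So the tour
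is infeasible if the $\alpha$-sum is positive, and of type (A) if it is negative. The $\alpha$-sum
is zero only if each role occurs once. In that case let $\ell_j$ be the level of the customer of
role $j$, and let $w$ be the total value. The terms $g$ sum to
\[
 (\ell_1+\ell_2+\ell_3-3\ell_4)+\frac{\ell_1^2+\ell_2^2+\ell_3^2-3\ell_4^2}{100m^2}
 +\frac w{1000m^2W},
\]
and this sum is at most $0$ by feasibility. The last two summands contribute at most $0.034$ in
absolute value, so the first one is not positive. If it is negative, the tour is of type (B). If it
is zero, the middle numerator equals $\sum_{j\le3}(\ell_j-\ell_4)^2$. Since $|w|\le4W$, this integer
must vanish, and then $w\le0$.
\end{proof}

We use the following theorem of Petrank \cite{P}. There are constants $B$ and $\gamma>0$ such that,
for instances with all degrees at most $B$, it is $\mathbf{NP}$-hard to distinguish whether there
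is a perfect matching or every matching has at most $(1-\gamma)q$ triples.

\begin{theorem}\label{thm:hard}
There are constants $\kappa,\varepsilon_0>0$ such that, for every fixed
$0<\varepsilon\le\varepsilon_0$, it is $\mathbf{NP}$-hard to find a solution of
{\sc Vehicle Routing} of cost at most $(1+\varepsilon)\OPT+\frac\kappa\varepsilon\MST$.
\end{theorem}
\begin{proof}
Take an instance from Petrank's theorem. Let $G$ be the graph on the elements and triples, called
\emph{sites}, in which every triple forms a clique with its three elements. Since $G$ has bounded
degree, a greedy coloring with $Q=O(1)$ colors gives different colors to any two elements at
distance at most $4$. We use this coloring, so $W=O(1)$.

Each customer lies at the site of its token. Customers at sites $z,z'$ in layers $i,i'$ have distance
\[
 \min\{2,\mathrm{dist}_G(z,z')\}+|i-i'|/m .
\]
All customers are at distance $5000$ from the depot. This is a metric. There are at most $4t$ sites,
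so $\MST=O(t)$.

Let $\Gamma:=10003$, and define the \emph{excess} of a tour as its length minus $\Gamma$ times its
load. The cost of a solution is $\Gamma m^2t$ plus its total excess. If there is a perfect matching,
each copy can be served by $t$ tours of length $\Gamma$, so $\OPT\le\Gamma m^2t$.

Call a tour \emph{good} if it is of type (C), stays in one layer, and visits its four sites along a
path of $G$. All other tours are \emph{bad}. A tour of type (A) has excess at least
$-3+\Gamma/2000>2$. A tour of type (B) or (C) visits four distinct sites, so its length is at least
$\Gamma$. A bad tour of type (C) has length at least $\Gamma+1/m$. Consequently good tours have
non-negative excess, and bad tours have excess at least $1/(4m)$.

Now suppose that every matching has at most $(1-\gamma)q$ triples. Consider any solution, and a copy
with $\beta$ customers in bad tours. Each good tour of this copy has a non-positive integer total
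value, and these values sum to at least $-\beta W$. So at most $\beta W$ of them are non-zero.

In a good tour of value zero, each element is within distance $3$ of the triple in $G$. It is thus
within distance $4$ of the corresponding element of that triple. By $(*)$ the two have the same
color, so they coincide. It follows that the good tours of value zero with marked tokens form a
matching. Counting the $q$ marked tokens of role $1$, this matching has at least $q-\beta(W+1)$
triples. Therefore $\beta\ge\gamma q/(W+1)=\Omega(t)$, as $t\le Bq$.

This holds for all $m^2$ copies, and a tour has at most four customers. So there are $\Omega(m^2t)$
bad tours, and
\[
 \OPT\ge\Gamma m^2t+\kappa_0mt
\]
for a constant $\kappa_0>0$. Let $\varepsilon_0:=\kappa_0/(3\Gamma)$ and
$m:=\lfloor\varepsilon_0/\varepsilon\rfloor$. Then $\varepsilon\Gamma m^2t\le\kappa_0mt/3$. Also
$\frac1\varepsilon\MST=O(mt)$, so $\frac\kappa\varepsilon\MST\le\kappa_0mt/3$ for a small enough
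constant $\kappa$. The stated guarantee would therefore distinguish the two cases.
\end{proof}

\section{Application: The Train Delivery Problem}\label{sec:train}

Here the customers lie in $[0,1]$, the depot is at $0$, and a tour costs twice the position of its
farthest customer.

\begin{theorem}\label{thm:train}
The following hold for {\sc Train Delivery}.
\begin{itemize}
\item[(a)] A solution of cost $\OPT_f+O\big(\sqrt{\OPT_f}\,\log^{3/2}(2+\OPT_f)+1\big)$ can be found
in deterministic polynomial time.
\item[(b)] There are instances with $\OPT\to\infty$ on which the set partitioning LP has additive
integrality gap $\Omega(\sqrt{\OPT})$.
\item[(c)] For every fixed $0<\theta<\frac12$, it is $\mathbf{NP}$-hard to find a solution of cost
$\OPT+O(\OPT^{1/2-\theta})$.
\end{itemize}
\end{theorem}
\begin{proof}
For (a), use Theorem~\ref{thm:main} with $\MST\le1$. Choose $\varepsilon$ as in
Corollary~\ref{cor:main}, with $\OPT_f$ in place of $\rho$.

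For (b) and (c), use the customers of Section~\ref{sec:lower} with an injective coloring $\chi$.
Place layer $i$ at position $\frac12+\frac i{2m}$. Then $Z:=2\sum_vs_vr_v$ lies between $m^2t$ and
$2m^2t$, and $Z\le\OPT\le8m^2t$. Define the excess of a tour $S$ with farthest position $r$ as
\[
 2r-2\sum_{v\in S}s_vr_v=2r\,(1-s(S))+2\sum_{v\in S}s_v(r-r_v)\ \ge\ 0 .
\]
The cost of a solution is $Z$ plus its total excess. If there is a perfect matching, then $\OPT=Z$.

Now call a tour good if it is of type (C) and stays in one layer. By Lemma~\ref{lem:gadget}, every
other tour has excess at least $1/(40000m)$. If all customers of some copy are in good tours, then
these tours all have value zero, and $(*)$ gives a perfect matching. So if there is no perfect
matching, at least $m^2/4$ tours are not good, and
\begin{equation}\label{eq:gap}
 \OPT\ge Z+m/160000 .
\end{equation}

For (b), let each $X_j$ be a copy of $\{0,1\}$ and let $\mathcal T=\{000,011,101,110\}$. Any two
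triples intersect, so there is no perfect matching and \eqref{eq:gap} holds. Each element has one
marked and one unmarked token. In every copy, take each triple once with its marked tokens and once
with its unmarked tokens, each time to the extent $\frac12$. This is a solution of the set
partitioning LP with zero excess. As $t=4$, the gap is $\Omega(m)=\Omega(\sqrt{\OPT})$.

For (c), take an arbitrary instance of {\sc 3-Dimensional Matching}, which is
$\mathbf{NP}$-complete \cite{GJ}, and let $m:=t^{\lceil1/\theta\rceil}$. Then
$\OPT^{1/2-\theta}=O(m^{1-2\theta}\sqrt t)=o(m)$. By \eqref{eq:gap}, the stated guarantee would
decide whether there is a perfect matching.
\end{proof}

\appendix
\section*{Appendix}
\section{Solving the LP relaxation}\label{sec:LP}

We prove Lemma~\ref{lem:LP}. Its assumptions imply that $a_{vR}\le n$ and $c_R>0$ for every route.
We start with the pricing problem.

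\begin{lemma}\label{lem:price}
Given non-zero rational prices $p\ge\mathbf0$, one can find a route with at most $k$ stops whose
ratio $p(R)/c_R$ is at least $1-4\varepsilon$ times the maximum ratio over all routes. The running
time is polynomial in $n$, $1/\varepsilon$ and the input length.
\end{lemma}
\begin{proof}
Let $R^*$ have the best ratio among the routes with at most $k$ stops. By trying polynomially many
candidates, we may assume that we know the largest price $P$ of a stop of $R^*$ and the length $D$
of its longest edge. Forbid stops of higher price and edges of greater length. Round the prices of
stops down to multiples of $\varepsilon P/k$. Round the edge lengths up to multiples of
$\varepsilon D/(k+1)$. Now the total price and the total length of a route with at most $k$ stops
each take only $O(k^2/\varepsilon)$ values.

For every number of stops, last customer, rounded price and rounded length, compute by dynamic
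programming a walk from $o$ of minimum load. Close each walk of load at most $1$ by an edge to $o$,
and return the route with the best true ratio. One of these routes has price at least
$(1-\varepsilon)p(R^*)$ and length at most $(1+\varepsilon)c_{R^*}$. By Lemma~\ref{lem:sparse}, its
ratio is at least $(1-2\varepsilon)\frac{1-\varepsilon}{1+\varepsilon}\ge1-4\varepsilon$ times the
maximum.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LP}]
We use the standard multiplicative weights method for covering programs \cite{PST,Y}. Let
$\eta:=\varepsilon/n$ and $N:=\lceil n(1+\ln n)/\varepsilon^2\rceil$. We select routes one at a
time. Let $b_v$ be the number of slots at $v$ in the routes selected so far. Put
$p_v:=(1-\eta)^{b_v}$ if $b_v<N$ and $p_v:=0$ otherwise, and let $\Phi:=\sum_vp_v$.

While $\Phi>0$, select the route given by Lemma~\ref{lem:price}. It has positive price, so there are
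at most $nN$ iterations. At the end, let $x_R$ be the number of times that $R$ was selected, divided
by $N$. Then $x$ is feasible.

An optimal solution $x^*$ of \eqref{eq:LP} has $\sum_Rx^*_Rp(R)\ge\Phi$, so some route has ratio at
least $\Phi/\OPT_f$. The selected route $R$ therefore satisfies
\begin{equation}\label{eq:ratio}
 p(R)\ge(1-4\varepsilon)\,c_R\,\Phi/\OPT_f .
\end{equation}
Since $\eta a_{vR}\le\varepsilon$, we have $(1-\eta)^{a_{vR}}\le1-(1-\varepsilon)\eta a_{vR}$. So the
new value of $\Phi$ is at most
\[
 \Phi-(1-\varepsilon)\eta\,p(R)\le\Phi\cdot\exp\big(-(1-5\varepsilon)\,\eta\,c_R/\OPT_f\big).
\]
Initially $\Phi\le n$, and before the last iteration
$\Phi\ge(1-\eta)^N\ge e^{-\eta N/(1-\varepsilon)}$. Thus all selected routes but the last have total
length at most
\[
 \frac{\ln n+\eta N/(1-\varepsilon)}{(1-5\varepsilon)\eta}\cdot\OPT_f
 =(1+O(\varepsilon))\,N\cdot\OPT_f .
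\]
The last route has $p(R)\le n\Phi$, so by \eqref{eq:ratio} its length is
$O(n)\OPT_f=O(\varepsilon N)\OPT_f$. Dividing by $N$ gives $c^Tx\le(1+O(\varepsilon))\OPT_f$.
\end{proof}

\end{document}
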